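# Multi-layer perceptrons with functional inputs can be learned in polynomial time: a recursive inverse regression approach

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider regression on a curve, or on a vector of high dimension, when the response depends on a fixed number of unknown linear indices and the noise has constant variance. We prove that a sample size and a computing time polynomial in the dimension and in the inverse accuracy are sufficient. The design may be any law comparable to a log-concave one. The link may be any function whose level sets have boundedly many connected components on affine subspaces. This covers all multi-layer perceptrons of a fixed architecture, uniformly in their weights, and all convex links. No linearity, coverage or eigenvalue gap condition is required. For functional inputs with smooth directions, we obtain a polynomial rate of convergence in polynomial time.

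## 1 Introduction

Predicting the composition of a sample from its spectrum and recognizing a phoneme from its periodogram are two standard problems in which the predictor is a curve. Fully nonparametric methods converge very slowly in this setting, so one usually assumes that the curve $X$ acts through a few indices:
$$Y=f(\langle X,a_1\rangle,\dots,\langle X,a_q\rangle)+\xi .\tag{1}$$
Both the link $f$ and the directions $a_j$ are unknown.

Ferré & Villa (2006) estimate the directions by functional sliced inverse regression (SIR; Li, 1991; Ferré & Yao, 2003) and then fit a perceptron. Their consistency theorems have three requirements. The design must satisfy the linearity condition, which is usually justified by ellipticity. The inverse regression curve must reveal every direction (coverage). Finally, a nonconvex criterion must be minimized globally. Optimal rates for functional SIR are now known under the first two requirements (Chen et al., 2023). Methods that avoid them, such as MAVE (Xia et al., 2002), start by smoothing in the full dimension.

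On the computational side, most results concern Gaussian inputs. Chen, Klivans & Meka (2021) and Diakonikolas et al. (2025) learn deep ReLU networks without biases, at a cost exponential in a power of the inverse accuracy. Damian, Lee & Bruna (2025) determine the dependence on the dimension for a given link, with constants that depend on that link. Kernel methods allow general bounded inputs, but their cost is exponential in the size of the weights (Goel & Klivans, 2019).

For log-concave inputs, the literature deals mainly with classification by halfspaces. Klivans, Long & Tang (2009) and Vempala (2010) treat intersections of halfspaces through the mean. Kane, Klivans & Meka (2013) treat functions of several halfspaces at fixed accuracy. The closest work is Diakonikolas, Kane & Ma (2026), who give efficient noise-tolerant learners for Boolean functions of a fixed number of halfspaces under log-concave laws. We claim no novelty for that case. To our knowledge, no fully polynomial bound was known under such designs for real-valued networks of arbitrary fixed depth with unrestricted weights, or for general convex links.

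In this paper, we prove such a bound for a class of links that contains all these examples. The idea is to repeat an inverse regression step inside convex cells, where log-concavity is preserved. The difficulty is to find a useful direction in a cell without any symmetry of the design. We show that a semidefinite relaxation of an optimal transport problem confines the search to a subspace of logarithmic dimension.

Section 2 presents the model. Section 3 gives the main results and the procedure. Section 4 deals with perceptrons and functional inputs, and Section 5 with applications. The proofs are in the Appendix.

## 2 The multi-index model

We begin with a predictor $W\in\mathbb R^d$; in Section 4 it will consist of $d$ measurements of a curve. We observe independent copies of $(W,Y)$ and write
$$m(W)=E(Y|W),\qquad R(g)=E(Y-g(W))^2 .$$

### 2.1 Regular designs

A law is called **$\kappa$-regular** if it has a density $w$ with respect to some log-concave probability $\lambda$, with $\sup w\le\kappa\inf w$. Then $1/\kappa\le w\le\kappa$. Log-concave laws are $1$-regular, and every density bounded above and below on a convex body is $\kappa$-regular for some $\kappa$. Affine maps and conditioning on a convex set preserve the property, with the same $\kappa$. We assume:

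> **(A1)** the law of $W$ is $\kappa$-regular;
>
> **(A2)** $EY^4\le1$, and $\operatorname{Var}(Y|W)\ge\sigma^2$ almost surely, for some $\sigma\ge0$.

### 2.2 Tame links

A Borel function $f:\mathbb R^q\to\mathbb R$ is called **$M$-tame** if, for every affine subspace $F$ and every open or closed half-line $I$, the set $F\cap f^{-1}(I)$ has at most $M$ connected components. No continuity is required. Tameness is preserved by clipping the values of $f$ and by precomposition with an injective affine map.

The lack of fit of the model is measured by
$$\Delta=\inf_{f,B}\ E\big(Y-f(BW)\big)^2-\sigma^2\ \ge 0,$$
where $f$ ranges over $M$-tame functions and $B$ over $q\times d$ matrices. In particular, $\Delta=0$ when $Y=f(BW)+\xi$ with $E(\xi|W)=0$ and $E(\xi^2|W)=\sigma^2$.

## 3 Recursive inverse regression

### 3.1 Main results

The *cost* of an algorithm is its number of observations plus its number of operations on real numbers. In the theorems, the positive constants $c,C$ depend only on $(q,M,\kappa)$. The algorithms know these three parameters, but not the law of $W$, nor $\sigma$, nor $\Delta$.

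**Theorem 1.** *There is an algorithm which, given $\varepsilon\in(0,1/2]$, has cost at most $(d/\varepsilon)^C$ and, under* (A1)–(A2), *returns with probability at least $1-\varepsilon$ a predictor $\hat m$ such that*
$$R(\hat m)\le\sigma^2+C\Delta^{c}+\varepsilon .$$

The predictor is piecewise constant and may use more than $q$ directions. It can then be used to find a reduction to $q$ indices.

**Theorem 2.** *There is an algorithm of cost at most $(d/\varepsilon)^C$ which, under* (A1)–(A2) *and if $\Delta\le(\varepsilon/d)^C$, returns with probability at least $1-\varepsilon$ a $q\times d$ matrix $\hat B$ such that*
$$E\big(m(W)-E(Y|\hat BW)\big)^2\le\varepsilon .$$

*Remark 1.* The bounds do not involve the covariance of $W$, the norm or conditioning of $B$, or any measure of signal strength. The term $C\Delta^c$ does not depend on $d$, which is what permits functional inputs.

*Remark 2.* Some restriction on the oscillation of $f$ is needed. Under lattice hardness assumptions, noisy periodic links cannot be learned in polynomial time even for Gaussian inputs (Song, Zadik & Bruna, 2021). Without (A1), no polynomial algorithm is known even for an intersection of two halfspaces (Alman, Patel & Servedio, 2026).

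*Remark 3.* The exponents given by the proof are very large. We claim neither minimax rates nor practical efficiency. If the conditional variance is not constant, then $\Delta>0$ and Theorem 1 does not give consistency.

### 3.2 The procedure

Suppose that $\sigma$ is known. For a convex cell $K$, let $P$ be the law of $W$ given $W\in K$, and put
$$\mu_K=E(Y|W\in K),\qquad v_K=\operatorname{Var}(Y|W\in K)-\sigma^2 .$$
Starting from $K=\mathbb R^d$, we proceed as follows.

1. For $\theta=0,1$, weight the observations in $K$ by $(Y-\mu_K+\theta\sqrt{v_K})^2-\sigma^2$. This defines a law $\nu$ for $W$, which plays the role of a slice in SIR.
2. Compute a relaxed coupling of $\nu$ and $P$ whose displacement has only $O(\log(1/\varepsilon))$ large principal directions.
3. Cut $K$ into slabs along each vector of a net in the span of these directions. Repeat steps 2 and 3 inside the slabs a bounded number of times.
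4. Keep the partition that minimizes the average of $\sqrt{v_{K'}}$ over its cells $K'$, and recurse.

Each round decreases this criterion by a constant factor, so $O(\log(1/\varepsilon))$ rounds suffice.

Several ingredients have precedents. The square-root criterion comes from Kearns & Mansour (1999). The second moment matrix of a displacement is used by Paty & Cuturi (2019), and moment relaxations of transport by Mula & Nouy (2024). The logarithmic dimension bound is in the spirit of the lemma of Chang (2002). Before step 2 we trim the tails of $\nu$, as in the filtering method of Diakonikolas et al. (2016).

## 4 Multilayer perceptrons

### 4.1 Tameness of perceptrons

**Proposition 1.** *Fix a feedforward architecture of any depth, with $q$ units in its first hidden layer and with logistic, hyperbolic tangent, softplus, ReLU or threshold activations. There is an $M$ such that, for all weights and biases, the output is an $M$-tame function of the $q$ linear forms entering the first layer. Moreover, every convex or concave function is $2$-tame.*

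### 4.2 A rate of convergence for functional inputs

Let $X$ take its values in a separable Hilbert space. We assume:

> **(A3)** every finite family of continuous linear forms of $X$ has a $\kappa$-regular law;
>
> **(A4)** model (1) holds with $f$ $M$-tame, $E(\xi|X)=0$, $E(\xi^2|X)=\sigma^2$ and $EY^4\le1$.

Let $W_d$ consist of $d$ continuous linear measurements of $X$, for instance spline or Fourier coefficients. Let $\beta_d\in[0,1]$ be the smallest number such that, for every $a$ in the span of the $a_j$, some affine function of $W_d$ predicts $\langle X,a\rangle$ with mean squared error at most $\beta_d\operatorname{Var}\langle X,a\rangle$.

**Theorem 3.** *There is an $\alpha=\alpha(q,M,\kappa)>0$ with the following property. Let $d=\lfloor N^\alpha\rfloor\ge2$. Under* (A3)–(A4), *an estimator computed from $N$ copies of $(W_d,Y)$, in time polynomial in $N$, satisfies*
$$E\big(\hat m(W_d)-E(Y|X)\big)^2\le C\beta_d^{\,c}+1/d$$
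*with probability at least $1-1/d$. The expectation is over a new observation.*

*Remark 4.* Suppose that $W_d$ consists of the first $d$ coefficients in an orthonormal basis. Then $\beta_d\to0$, so the estimator is consistent. If the expansions of the $a_j$ converge at any polynomial rate, the error is $O(N^{-c'})$ for some $c'>0$.

## 5 Applications

### 5.1 Regression

Assumption (A3) holds for Gaussian processes, and for Gaussian processes conditioned to stay in a convex set. It also holds for Karhunen–Loève expansions with independent uniform, Laplace or exponential scores, for which the linearity condition generally fails. Under all these designs, Theorem 3 applies to every perceptron of Proposition 1.

Coverage can fail even for a centered Gaussian curve. If $g$ is the logistic function, the two-neuron link $g(z+1)-g(z-1)$ is even. With independent noise, $E(X|Y)=0$ and SIR finds no direction. Theorems 1 to 3 still apply.

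### 5.2 Classification

Let $Y\in\{-1,1\}$, and let $f$ be an $M$-tame function with values $\pm1$, such as the decision rule of a perceptron.

If $Y$ equals $f(BW)$ flipped independently with probability $p<1/2$, then $\Delta=0$. The sign of $\hat m$ then differs from $f(BW)$ with probability at most $\varepsilon/(1-2p)^2$.

If instead the labels are altered arbitrarily with total probability $p$, take $\sigma=0$. Then $\Delta\le4p$, and the misclassification probability is at most $Cp^c+\varepsilon$.

## A Appendix

We write $D(\cdot\|\cdot)$ for relative entropy, $H$ for differential entropy and $\mathcal W_2$ for the quadratic Wasserstein distance. For a symmetric matrix $J$, $\operatorname{tr}J_+$ is the sum of its positive eigenvalues. A vector is *standardized* if it has mean zero and identity covariance. We may assume that $\operatorname{Cov}W$ is nonsingular, since $d+1$ observations almost surely span the affine hull of its support.

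The following facts are used.

**(F1)** A real $\kappa$-regular variable with $EV^2\le2$ satisfies $\Pr(|V|>t)\le Ce^{-t/C}$. A standardized $\kappa$-regular vector of dimension at most $q$ has density at most $C$. Both follow from the log-concave case (Lovász & Vempala, 2007).

**(F2)** Let $U$ be standardized and log-concave in $\mathbb R^k$, let $G$ be an independent standard Gaussian vector, and put $A_t=\operatorname{Cov}(U|\sqrt tU+G)$. Then $E\operatorname{tr}A_t\ge k(1-C_0t)$ with $C_0$ universal (Guan, 2024; see Klartag & Lehec, 2024, Section 2). Also $\frac d{dt}H(\sqrt tU+G)=\frac12E\operatorname{tr}A_t$ (Guo et al., 2005).

**(F3)** If $\lambda=e^{-V}dx$ is a log-concave probability on $\mathbb R^k$, then $\log E_\lambda e^{-a(V-H(\lambda))}\le ka^2/2$ for $a\ge0$ (Fradelizi et al., 2016).

**(F4)** If $\lambda'\propto e^{-t|x|^2}\lambda$ with $\lambda$ log-concave, then $\mathcal W_2^2(\pi,\lambda')\le D(\pi\|\lambda')/t$ for every probability $\pi$ (Bobkov & Ledoux, 2000).

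**(F5)** For $0<\delta<1$ there is an integer $k_0=k_0(\delta,\kappa)$ with the following property. For every real $\kappa$-regular $V$ with $EV^2\le\pi^2+1/\delta$, some polynomial $p\ge\cos$, of degree at most $2k_0$ and with coefficients bounded by $k_0$, satisfies $Ep(V)<E\cos V+\delta/8$.

For a single law determined by its moments, the existence of $p$ in (F5) is M. Riesz's theorem on one-sided approximation (Freud, 1971, Chapter II). To get uniformity, note that by (F1) our laws lie in a weakly compact set $\{Ee^{|V|/C'}\le2\}$. On this set the moments are continuous and determine the law. The strict inequality therefore persists on a neighbourhood of each law, and a finite cover gives $k_0$.

### A.1 Theorem 1

#### Transport

The first lemma is an entropic form of a lower deviation bound for the Euclidean norm. Sharper bounds of this kind are due to Brazitikos & Milman (2026); we include a short proof of the form we need.

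**Lemma 1.** *Let $\lambda$ be log-concave with covariance $0\prec\Sigma\preceq I$. For $0<\zeta<1$ and every probability $\nu$ with finite second moments,*
$$\operatorname{tr}\operatorname{Cov}\nu\ge(1-\zeta)\operatorname{tr}\Sigma-C\zeta^{-3}D(\nu\|\lambda).$$

*Proof.* Write $D=D(\nu\|\lambda)$, which we may assume finite. First let $\lambda$ be standardized in $\mathbb R^k$. For $t\le1$, let $\lambda_t=e^{-V}dx$ and $\nu_t$ be the laws of $\sqrt tU+G$ when $U\sim\lambda$ and $U\sim\nu$. By (F2) and the maximum entropy property of Gaussian laws,
$$H(\lambda_t)\ge H(G)+\frac{kt}2-\frac{C_0kt^2}4,\qquad H(\nu_t)\le H(G)+\frac t2\operatorname{tr}\operatorname{Cov}\nu .$$
The law $\lambda_t$ is log-concave and $D(\nu_t\|\lambda_t)\le D$. The variational formula for relative entropy, together with (F3) for $a=t^2$, gives $E_{\nu_t}V\ge H(\lambda_t)-kt^2/2-D/t^2$. Hence
$$H(\nu_t)=E_{\nu_t}V-D(\nu_t\|\lambda_t)\ge H(\lambda_t)-kt^2/2-2D/t^2 .$$
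It follows that $\operatorname{tr}\operatorname{Cov}\nu\ge k\big(1-(1+C_0/2)t\big)-4D/t^3$. Take $t=\zeta/(1+C_0/2)$.

In general, write $\Sigma=\int_0^1\Pi_u\,du$, where $\Pi_u$ projects on the eigenspaces with eigenvalue above $u$. Apply the first case to $\Pi_u\Sigma^{-1/2}(x-E_\lambda x)$ and integrate in $u$. ∎

**Lemma 2.** *Let $P$ be $\kappa$-regular, with nonsingular covariance and $E_Pxx^T\preceq2I$. Let $0<\zeta<1$, and suppose that $E_\nu xx^T\preceq E_Pxx^T+\zeta I$. There is a coupling $(U,U')$ of $\nu$ and $P$ such that $J=E(U-U')(U-U')^T$ satisfies*
$$\operatorname{tr}(J-6\zeta I)_+\le C_\zeta\big(1+D(\nu\|P)\big),$$
*where $C_\zeta$ depends only on $\zeta$ and $\kappa$.*

*Proof.* Let $\lambda$ be the log-concave law associated with $P$, so that $E_\lambda xx^T\preceq2\kappa I$. Fix $0\prec A\preceq I$, and put
$$Q(x)=x^TAx,\qquad \zeta'=\frac{\zeta}{2\kappa^2},\qquad b=(1-\zeta')\operatorname{tr}(A\operatorname{Cov}\lambda),\qquad\lambda'\propto e^{-tQ}\lambda .$$
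Apply Lemma 1 to $\lambda$ and $\lambda'$ in the coordinates $A^{1/2}x/\sqrt{2\kappa}$. For $t=t(\zeta,\kappa)>0$ small enough, it gives
$$-\log E_\lambda e^{-tQ}=tE_{\lambda'}Q+D(\lambda'\|\lambda)\ge tb.\tag{2}$$
In particular $E_\lambda(b-Q)_+\le1/t$. Since $E_\lambda(Q-b)\le2\kappa\zeta'\operatorname{tr}A+2\kappa$, we get
$$E_P(Q-b)\le\kappa E_\lambda(Q-b)_+\le\zeta\operatorname{tr}A+C_\zeta,\qquad E_\nu(Q-b)\le2\zeta\operatorname{tr}A+C_\zeta .$$

Let $\mathcal W_A$ be the Wasserstein distance in the coordinates $A^{1/2}x$. By (F4) and (2), for every $\pi$,
$$\mathcal W_A^2(\pi,\lambda')\le D(\pi\|\lambda')/t\le D(\pi\|\lambda)/t+E_\pi(Q-b).$$
Use this for $\pi=\nu$ and $\pi=P$, with $D(\pi\|\lambda)\le D(\pi\|P)+\log\kappa$. The triangle inequality yields
$$\inf_J\operatorname{tr}A(J-6\zeta I)\le C_\zeta\big(1+D(\nu\|P)\big),$$
where $J$ ranges over the matrices obtained from couplings. These form a bounded convex set, so the bound extends to $0\preceq A\preceq I$ by continuity. The maximum of $\operatorname{tr}A(J-6\zeta I)$ over such $A$ is $\operatorname{tr}(J-6\zeta I)_+$. The minimax theorem gives the result, after increasing $C_\zeta$ by one. ∎

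#### Search for a partition

In Lemmas 3 and 4, $P$ is $\kappa$-regular with nonsingular covariance, and $\nu=hP$ is a probability with $\|h\|_{L^2(P)}\le\Lambda$ for a known $\Lambda\ge2$. "Polynomial" means bounded by a power of $d\Lambda$ whose exponent depends only on $\kappa$ and on the parameter $\delta$ below.

The procedures draw samples from $P$, and request integrals $\int\psi\,d\nu$, with $|\psi|\le1$, to inverse polynomial accuracy. Functions with polynomial $L^4(P)$ norm can also be integrated, since clipping $\psi$ at level $T$ changes the integral by at most $\Lambda\|\psi\|_{L^4(P)}^2/T$. The conclusions hold whenever all estimates have the requested accuracy.

All partitions are into convex polyhedra. For a partition $\mathcal P$, put
$$\operatorname{sep}\mathcal P=\sum_{K\in\mathcal P}|\nu(K)-P(K)|,\qquad\operatorname{size}\mathcal P=\sum_{K\in\mathcal P}\sqrt{P(K)} .$$
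The cells of mass at most $\tau$ have total mass at most $\sqrt\tau\operatorname{size}\mathcal P$. An affine function $\ell$ is a **$\delta$-witness** if
$$\operatorname{Var}_P\ell\le1/\delta\qquad\text{and}\qquad|E_\nu\cos\ell-E_P\cos\ell|\ge\delta .$$

**Lemma 3.** *Let $0<\delta<1$. There are $c,C>0$, depending only on $\delta$ and $\kappa$, and a polynomial procedure which lists at most $\Lambda^C$ partitions, each of size at most $C$. For every $\delta$-witness $\ell$, some listed partition satisfies*
$$\operatorname{sep}\mathcal P\ge c\qquad\text{or}\qquad\operatorname{Var}_P\big(E_P(\ell|\mathcal P)\big)\ge c .$$

*Proof.* Put $\zeta=\delta^3/1000$, and let $n$ be a large integer depending only on $\delta$ and $\kappa$. Standardize with the empirical mean and covariance of a polynomial sample. By (F1) and Chebyshev's inequality, we may then assume that $\|\operatorname{Cov}P-I\|\le\zeta$ and $\Sigma:=E_Pxx^T\preceq2I$. For a unit vector $v$, let $\mathcal S_v$ be the partition by the hyperplanes $v\cdot x=j/n^2$, $|j|\le n^3$. It has a bounded number of cells.

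*Step 1: trimming.* Start with $G=\mathbb R^d$. By estimating $\nu(G)$ and $\int_Gxx^Td\nu-\Sigma$, we can certify one of the following:

- (i) $\nu(G)\le1-\zeta$;
- (ii) $\nu(G)\ge1-2\zeta$ and $\int_Gxx^Td\nu\preceq\Sigma+4\zeta I$;
- (iii) $\int_G(v\cdot x)^2d\nu\ge v^T\Sigma v+3\zeta$ for a known unit vector $v$.

In case (iii), consider the sets $G\cap\{\pm v\cdot x>j\}$ for integers $j\ge n$. By (F1) and the Cauchy–Schwarz inequality, their $\nu$-mass is at most $j^{-3}$ once $j\ge j_1=O(\log\Lambda)$. We estimate the masses of the others. Either we find one of mass at least $j^{-3}$, or we certify that all have mass at most $2j^{-3}$.

In the first event, remove that set from $G$ and repeat the step. This can happen at most $j_1^3$ times. In the second event,
$$\int_G\big((v\cdot x)^2-n^2\big)_+d\nu\le\sum_{j\ge n}4(2j+1)j^{-3}\le\zeta .$$
Thus $\psi=\min((v\cdot x)^2,n^2)$ satisfies $E_\nu\psi-E_P\psi\ge2\zeta$. On each cell of $\mathcal S_v$, $\psi$ varies by at most $2/n\le\zeta$. Hence $\operatorname{sep}\mathcal S_v\ge\zeta/n^2$, and we output $\mathcal S_v$.

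In case (i), output the partition formed by $G$ and the removed sets. A set $K$ removed at level $j$ has $P(K)\le Ce^{-j/C}\le j^{-6}$ and $\nu(K)\ge j^{-3}$. So $\sqrt{P(K)}\le\nu(K)$ and $P(K)\le\nu(K)/2$. The partition therefore has size at most $2$ and separation at least $\zeta/2$.

In case (ii), put $\nu'=\nu(\cdot|G)$. Then $E_{\nu'}xx^T\preceq\Sigma+10\zeta I$ and $D(\nu'\|P)\le2\log(2\Lambda)$. Lemma 2 gives a coupling $(U,U')$ of $\nu'$ and $P$ with
$$\operatorname{tr}(J-60\zeta I)_+\le r:=C\log\Lambda.\tag{3}$$
The remaining steps treat this case.

*Step 2: relaxation.* Take $k_0$ from (F5), and put $\rho(x')=(1+|x'|^2)^{k_0}$. Let $\mathcal Y$ be the set of linear functionals $y$ on polynomials in $x'$ of degree at most $2k_0$ such that
$$y(1)=1,\qquad y(p^2)\ge0\ \text{ whenever }\deg p\le k_0,\qquad y(\rho)\le T .$$
We identify $y$ with its vector of values on monomials; these values are bounded by $T$. To each Borel map $x\mapsto y_x\in\mathcal Y$, associate
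$$\bar y=\int y_x\,d\nu'(x),\qquad J=\int y_x\big((x'-x)(x'-x)^T\big)\,d\nu'(x).$$
These pairs form a convex set $\mathcal Q$. Let $\mathcal T$ be the convex set of pairs $(E_P,J)$ with $J$ symmetric and satisfying (3).

For a polynomial choice of $T$, the Euclidean distance between $\mathcal Q$ and $\mathcal T$ is below any prescribed inverse polynomial. To see this, take $y_x(p)=E(p(U')|U=x)$, and replace $y_x$ by evaluation at $0$ on $\Omega=\{x:y_x(\rho)>T\}$. We have
$$E[\rho(U');U\in\Omega]\le E\rho(U')^2/T,$$
and $E\rho(U')^2$ is polynomial by (F1). This bounds the change in each coordinate of $\bar y$. The change in $J$ is at most $E[2|U||U'|+|U'|^2;U\in\Omega]$, which is small by the Cauchy–Schwarz inequality.

We now minimize $\frac12\operatorname{dist}(\cdot,\mathcal T)^2$ over $\mathcal Q$ by the Frank–Wolfe method (see Jaggi, 2013). The gradient is $1$-Lipschitz and is computed from a spectral decomposition. To minimize a linear function over $\mathcal Q$, it suffices to choose $y_x$ separately for each $x$, by a semidefinite program over $\mathcal Y$. This program is solvable in polynomial time to the required accuracy: $\mathcal Y$ has polynomial dimension and diameter, and contains, within $\{y(1)=1\}$, a ball of inverse polynomial radius around the standard Gaussian functional. The resulting point of $\mathcal Q$ is a vector of $\nu'$-integrals, which we estimate.

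The diameter $L$ of $\mathcal Q$ is polynomial. The iterates are convex combinations of these points, so their estimation errors do not accumulate. Each linear minimization is therefore accurate to a prescribed inverse polynomial $\iota$. With step sizes $\gamma_i=2/(i+2)$, the optimality gaps satisfy
$$e_{i+1}\le(1-\gamma_i)e_i+\gamma_i\iota+\gamma_i^2L^2/2,$$
so $e_i\le\iota+2L^2/(i+2)$ for $i\ge1$.

After polynomially many steps, we project the estimated iterate on $\mathcal T$. This produces a matrix $\hat J$ satisfying (3). Moreover, some $(\bar y,J)\in\mathcal Q$ has $\|J-\hat J\|\le\zeta$ and $\bar y$ within a prescribed inverse polynomial of $E_P$. For unit $u$,
$$u^TJu\le2E_{\nu'}(u\cdot x)^2+2\bar y\big((u\cdot x')^2\big)\le9,$$
so $\hat J\preceq10I$.

Let $S$ be the span of the eigenvectors of $\hat J$ with eigenvalue above $61\zeta$. By (3), $\dim S\le r/\zeta=O(\log\Lambda)$. Output the trivial partition and the $\mathcal S_v$, for $v$ in a $1/2$-net of the unit sphere of $S$. Normalized lattice points provide such a net with $e^{O(\dim S)}$ elements.

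*Step 3: correctness.* Let $\ell=\ell_0+w\cdot x$ be a $\delta$-witness, so that $|w|^2\le2/\delta$. After adding a multiple of $\pi$, we may assume that $|E_P\ell|\le\pi$ and $E_\nu\cos\ell-E_P\cos\ell\ge\delta$. Take $p$ from (F5) for the law of $\ell$ under $P$. For each real $a$, the polynomial
$$b\mapsto p(b)+\frac\delta8+\frac2\delta(a-b)^2-\cos a$$
is nonnegative, since $|a-b|\le\delta/8+2(a-b)^2/\delta$. Being univariate, it is a sum of squares. Substitute $a=\ell(x)$ and $b=\ell(x')$, apply $y_x$, and integrate:
$$E_{\nu'}\cos\ell\le\bar y(p(\ell))+\frac\delta8+\frac2\delta w^TJw\le E_P\cos\ell+\frac{3\delta}8+\frac2\delta w^TJw .$$
Since $E_{\nu'}\cos\ell\ge E_\nu\cos\ell-4\zeta$, we obtain $w^TJw\ge\delta^2/4$. On the other hand,
$$w^TJw\le62\zeta|w|^2+10|\Pi_Sw|^2\le\delta^2/8+10|\Pi_Sw|^2 .$$
Hence $|\Pi_Sw|\ge\delta/9$. Some $v$ in the net then has $v\cdot w\ge\delta/11$, and so $\operatorname{Cov}_P(\ell,v\cdot x)\ge\delta/12$.

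For $n$ large, (F1) gives $\|v\cdot x-E_P(v\cdot x|\mathcal S_v)\|_{L^2(P)}\le\delta^{3/2}/24$. Therefore
$$\operatorname{Cov}_P\big(E_P(\ell|\mathcal S_v),v\cdot x\big)=\operatorname{Cov}_P\big(\ell,E_P(v\cdot x|\mathcal S_v)\big)\ge\delta/24,$$
and the variance of $E_P(\ell|\mathcal S_v)$ is at least $(\delta/24)^2/2$. ∎

**Lemma 4.** *Lemma 3 remains true, with other constants, if its conclusion is replaced by $\operatorname{sep}\mathcal P\ge c$ alone.*

*Proof.* Let $c'\le1\le C'$ be the constants of Lemma 3 for $\delta'=\delta^2/32$. Put $c=c'\delta/40$ and $i_0=\lceil8/(c'\delta^2)\rceil+1$. Choose $\tau_0>0$ with $\sqrt{2\tau_0}\,C'^{\,i_0}\le\delta/32$.

Start from the trivial partition and perform $i_0$ rounds. In a round, for each current partition, select the cells for which estimates certify $P(K)\ge\tau_0$ and $\nu(K)\ge\tau_0/2$. We arrange that all cells with $P(K)\ge2\tau_0$ and $\nu(K)\ge\tau_0$ are selected. Apply Lemma 3, with $\delta'$ and $2\Lambda/\tau_0$, to the conditional laws $P_K,\nu_K$ in each selected cell. Form all refinements obtained by choosing, in each selected cell, a listed partition or the trivial one.

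Output the partitions of all rounds. At most $1/\tau_0$ cells are selected at a time, so there are at most $\Lambda^C$ partitions. Each has size at most $C'^{\,i_0}$.

Let $\ell$ be a $\delta$-witness, and suppose that all these partitions have separation below $c$. Take a partition $\mathcal P$ obtained before the last round. Put $d_K=|E_{\nu_K}\cos\ell-E_{P_K}\cos\ell|\le2$, with $\nu_K=P_K$ if $\nu(K)=0$. Then $\sum_KP(K)d_K\ge\delta-c$. Discard three kinds of cells:

- those with $P(K)<2\tau_0$, of total mass at most $\delta/32$;
- those with $\operatorname{Var}_{P_K}\ell>1/\delta'$, of total mass at most $\delta/32$;
- those with $\nu(K)<P(K)/2$, of total mass at most $2c$.

The remaining cells with $d_K\ge\delta/4$ have total mass at least
$$\tfrac12\big(\delta-c-\delta/4-\delta/8-4c\big)\ge\delta/4 .$$
Each of them is selected, and $\ell$ is a $\delta'$-witness in it. Refine each by the partition that Lemma 3 provides for $\ell$.

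If the first alternative of Lemma 3 held on mass at least $\delta/8$, the refinement would have separation at least $c'\delta/8-c\ge c$. So the second holds on mass at least $\delta/8$, and $E_P\operatorname{Var}_P(\ell|\mathcal P)$ decreases by at least $c'\delta/8$. This quantity starts at most at $1/\delta$, so it cannot decrease in this way $i_0$ times. ∎

#### Splitting a cell

A set is called *mixed* for $A$ if it meets both $A$ and its complement. The next lemma is a standard count in the style of Vitushkin's variations.

**Lemma 5.** *Let $A\subset\mathbb R^k$ be the preimage of a half-line under an $M$-tame function. Divide a cube into $n^k$ equal closed cubes. At most $4^{k+1}M(n+1)^{k-1}$ of them are mixed for $A$.*

*Proof.* Each mixed cube has a minimal mixed face, of some dimension $j\ge1$. On a line, $A$ has fewer than $2M$ boundary points, so each grid line contains at most $4M$ mixed edges.

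If $j\ge2$, the facets of a minimal mixed face are unmixed and form a connected set. Its relative boundary therefore lies entirely in $A$ or entirely in $A^c$. Its relative interior then contains a whole component of $F\cap A^c$ or of $F\cap A$, where $F$ is its affine hull. So each grid subspace $F$ contains at most $2M$ such faces of its own dimension.

There are at most $2^k(n+1)^{k-1}$ grid subspaces of positive dimension, and each face belongs to at most $2^k$ cubes. ∎

Fix $s\in[0,\sigma^2]$, and from now on put $v_K=\operatorname{Var}(Y|W\in K)-s\ge0$. We write $\Pr(K)$ for $\Pr(W\in K)$.

**Lemma 6.** *There are constants $\gamma,c_2\in(0,1)$ and $C_2\ge1$, depending only on $(q,M,\kappa)$, with the following property. Let $0<\tau,\eta\le1$. Let $K$ be a convex cell with $\Pr(K)\ge\tau$ and $v_K\ge\eta^2$, and suppose that*
$$E(Y-f(BW))^2\le s+\gamma\tau\eta^2\tag{4}$$
*for some $M$-tame $f$ and some $B$. At a cost polynomial in $d/(\tau\eta)$, we can partition $K$ into convex cells $K'$ such that*
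$$\sum_{K'}\Pr(K'|K)\sqrt{v_{K'}}\le(1-c_2)\sqrt{v_K},\qquad\sum_{K'}\sqrt{\Pr(K'|K)}\le C_2 .$$

*Proof.* Let $P$ be the law of $W$ given $K$. Expectations and norms of functions of $W$ refer to $P$. Put
$$g=\frac{m-\mu_K}{\sqrt{v_K}},\qquad\tilde g=\frac{f(BW)-\mu_K}{\sqrt{v_K}},\qquad e=\frac{\operatorname{Var}(Y|W)-s}{v_K}\ge0 .$$
Then $Eg=0$ and $E(g^2+e)=1$. By (4), $E(g-\tilde g)^2+Ee\le\gamma$. For $\theta\in\{0,1\}$, define
$$h_\theta=\frac{(g+\theta)^2+e}{1+\theta^2},\qquad\tilde h_\theta=\frac{(\tilde g+\theta)^2}{1+\theta^2}.$$
Each $h_\theta$ is a probability density, and $\|h_\theta-\tilde h_\theta\|_1\le6\sqrt\gamma$. Moreover
$$h_\theta(W)=\frac{E\big[(Y-\mu_K+\theta\sqrt{v_K})^2-s\,\big|\,W\big]}{(1+\theta^2)v_K}.$$
Since $E(Y^4|K)\le1/\tau$, we have $\|h_\theta\|_2\le C/(\sqrt\tau\eta^2)$. The same formula shows that integrals under $\nu=h_\theta P$ can be estimated at polynomial cost, after estimating $\mu_K$ and $v_K$. So Lemma 4 can be run.

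*One of the densities is far from constant.* Suppose that $\|h_\theta-1\|_1<1/4$ for both $\theta$. Since $g=(h_1-1)-(h_0-1)/2$, we get $\|g\|_1<3/8$. But then
$$7/8<E\min(h_0,1)\le E\sqrt{h_0}\le\|g\|_1+\sqrt\gamma,$$
which is false for $\gamma\le1/4$. Fix $\theta$ with $\|h_\theta-1\|_1\ge1/4$, and drop the index. Then $E(1-h)_+\ge1/8$. For small $\gamma$ we get $E(1-\tilde h)_+\ge1/9$, and hence
$$P(\tilde h\le17/18)\ge1/18 .$$

*There is a witness.* Write $BW$ as an injective affine image of a vector $Z\in\mathbb R^k$, $k\le q$, which is affine in $W$ and standardized under $P$. We have $k\ge1$, since otherwise $\tilde h$ would be a constant within $6\sqrt\gamma$ of $1$. The event $\{\tilde h\le17/18\}$ has the form $\{Z\in A\}$, where $A$ is the intersection of two sets covered by Lemma 5.

Divide $[-L,L]^k$ into $n^k$ cubes. By (F1) and Lemma 5, the probability that $Z$ falls outside this box or in a cube mixed for $A$ is at most $k/L^2+CL^k/n$. Choose constants $L$ and $n$ that make this at most $1/36$. Then some cube $Q\subset A$ has $P(Z\in Q)\ge1/(36n^k)$.

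The density of $Z$ is bounded. Hence there is a translate $\chi$ of a fixed smooth function with $0\le\chi\le\mathbf 1_Q$ and $E\chi(Z)\ge c_1:=1/(72n^k)$. For small $\gamma$,
$$E[(1-h)\chi(Z)]\ge c_1/18-6\sqrt\gamma\ge c_1/20 .$$
Write $\chi$ as a Fourier integral. The modulus of its transform is a fixed integrable function, and $|E(1-h)e^{i\omega\cdot Z}|\le2$ for all $\omega$. So some $\omega$ with $|\omega|\le C$ satisfies $|E(1-h)e^{i\omega\cdot Z}|\ge c$. After adding a suitable phase, $\omega\cdot Z$ is a $\delta$-witness for a constant $\delta=\delta(q,M,\kappa)$.

*Separation decreases the criterion.* Run Lemma 4 for both values of $\theta$. For one of them, some listed $\mathcal P$ has $\|E(h_\theta|\mathcal P)-1\|_1\ge c$. Put
$$a=E(h_0|\mathcal P),\qquad b=E(g|\mathcal P),\qquad V=\sqrt{a-b^2}.$$
On a cell $K'$, $V$ equals $\sqrt{v_{K'}/v_K}$. Define $u\in[0,\sqrt2]$ by
$$u^2=2(1-EV)=E(V-1)^2+Eb^2 .$$
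Then
$$\|a-1\|_1\le\|V-1\|_2\|V+1\|_2+Eb^2\le4u,\qquad\|E(h_1|\mathcal P)-1\|_1=\big\|\tfrac12(a-1)+b\big\|_1\le3u .$$
Hence $u\ge c/4$, that is, $EV\le1-c^2/32$.

For any listed partition, the criterion is the sum over its cells of $(p_0p_2-p_1^2-sp_0^2)^{1/2}$, where $p_j=E(Y^j\mathbf 1_{K'}|K)$. We estimate it to within $c^2\eta/128$ and keep the best partition. This gives the lemma with $c_2=c^2/64$. ∎

#### End of the proof

For $\eta\le1/2$, put $j=\lceil c_2^{-1}\log(1/\eta)\rceil$ and $\tau=\eta^4/(2C_2^{2j})$. There is a constant $C_3$ such that $\beta:=\eta^{C_3}\le\gamma\tau\eta^2$ for all such $\eta$. Suppose first that
$$\Delta\le\beta/3\qquad\text{and}\qquad\max(0,\sigma^2-\beta/2)\le s\le\sigma^2,$$
so that (4) holds.

Perform $j$ rounds, starting from $\mathbb R^d$. In each round, examine the cells created in the previous one. Estimates either certify $\Pr(K)\ge\tau$ and $v_K\ge\eta^2$, in which case we split $K$ by Lemma 6, or certify $\Pr(K)\le2\tau$ or $v_K\le2\eta^2$, in which case we leave it. At most $1/\tau$ cells are split in a round.

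The final partition satisfies $\sum\sqrt{\Pr(K)}\le C_2^j$. Its cells of mass at most $2\tau$ therefore have total mass at most $\eta^2$. Let $v$ be the function equal to $v_K$ on each final cell $K$. By (A2), $Ev^2\le1$. The contributions to $E\sqrt v$ are:

- at most $(1-c_2)^j\le\eta$ from the cells created in the last round;
- at most $\sqrt2\,\eta$ from the cells with $v_K\le2\eta^2$;
- at most $\eta$ from the cells of mass at most $2\tau$, by the Cauchy–Schwarz inequality.

Hölder's inequality now gives
$$Ev\le(E\sqrt v)^{2/3}(Ev^2)^{1/3}\le(4\eta)^{2/3}.$$

On each cell certified to have mass at least $\tau$, predict by an estimate of $\mu_K$ with squared error at most $\eta$. On the other cells, which have mass at most $2\tau$, predict $0$; they add at most $\eta$ to the risk, by (A2). Thus
$$R(\hat m)\le s+(4\eta)^{2/3}+2\eta\le\sigma^2+5\eta^{2/3}.\tag{5}$$

Since $\sigma$ and $\Delta$ are unknown, we run this construction for every dyadic $\eta\in[\varepsilon^2/200,1/2]$ and every multiple $s\in[0,1]$ of $\beta/2$. A run is aborted if it exceeds its polynomial cost bound, and its predictions are clipped at $1/\tau$. We add the zero predictor to the candidates and select one on a validation sample, to within $\varepsilon/2$ of the smallest risk.

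Consider the smallest $\eta$ in the range with $\Delta\le\eta^{C_3}/3$. Either $5\eta^{2/3}\le\varepsilon/2$, or $\eta\le2(3\Delta)^{1/C_3}$. In both cases (5) gives the announced bound. If there is no such $\eta$, then $\Delta$ exceeds a positive constant and the zero predictor suffices.

Finally, the algorithm makes polynomially many estimates, each to inverse polynomial accuracy and each based on variables of polynomial variance. We use fresh observations for each. Chebyshev's inequality and a union bound make the total failure probability at most $\varepsilon$, at cost $(d/\varepsilon)^C$. ∎

### A.2 Theorem 2

**Lemma 7.** *Let $Z\in\mathbb R^k$, $k\le q$, be standardized and $\kappa$-regular, and let $E|Z-Z'|^2\le\beta$. If $f$ is $M$-tame and $|f|\le T$, then $E(f(Z)-f(Z'))^2\le CT^2\beta^c$.*

*Proof.* We may assume that $k\ge1$ and $0<\beta\le1$. Put $n=\lceil\beta^{-1/3}\rceil$ and $L=n^{1/(k+2)}$, and divide $[-2L,2L]^k$ into cubes of side $L/n$.

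Suppose that $|Z|_\infty\le L$, that $|Z-Z'|\le L/n$, and that exactly one of $Z,Z'$ lies in $\{f>t\}$. The segment $[Z,Z']$ is connected, so it meets a mixed cube. By Lemma 5, (F1) and Chebyshev's inequality, the probability that exactly one of $Z,Z'$ lies in $\{f>t\}$ is therefore at most
$$C(L^k/n+L^{-2}+\beta n^2)\le C\beta^c .$$
Integrate over $t\in[-T,T]$, and use $|f(Z)-f(Z')|\le2T$. ∎

*Proof of Theorem 2.* Assume $d>q$, the other case being trivial. Let $P$ be the law of $W$, and let $\iota$ be an inverse polynomial in $d/\varepsilon$, chosen last. For a large enough $C$ in the statement, Theorem 1 gives $\hat m$ with $\|\hat m-m\|_2^2\le\iota$, and some $(f,B)$ has $\|f(BW)-m\|_2^2\le\iota$. Clip both functions at $T=10/\sqrt\varepsilon$, and call the results $\hat g$ and $g$. By (A2),
$$\|\hat g-g\|_2^2\le4\iota,\qquad\|g-m\|_2\le\sqrt\iota+1/T .$$

Standardize $W$ empirically, and let $p$ be the density of the log-concave law associated with $P$. For a large constant $C$, the convex set $\{p\ge e^{-Cd}\sup p\}$ has probability as close to $1$ as we wish (Lovász & Vempala, 2007, Lemma 5.16). By (F1) and the Paley–Zygmund inequality, there is a $c>0$ such that every halfspace $\{v\cdot x\ge c\}$, $|v|=1$, has probability at least $c$. By separation, the convex set contains the ball $\{|u|<c\}$.

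For $u$ in this ball, log-concavity gives $p((1-t)x+tu)\ge e^{-Cdt}p(x)$. Hence, for $t\le1/(2d)$,
$$\operatorname{Law}\big((1-t)W+tu\big)\le CP.\tag{6}$$

Let $\varphi$ be a smooth product density supported in the ball, with Fisher information polynomial in $d$. Put
$$F(x)=\int g\big((1-t)x+tu\big)\varphi(u)\,du,$$
and define $\hat F$ from $\hat g$ in the same way. Replacing $W$ by $(1-t)W+tu$ moves the standardized indices by at most $Ct$ in $L^2$. By Lemma 7, an inverse polynomial choice of $t$ gives $\|F-g\|_2\le\sqrt\varepsilon/10$. Moving the derivative onto $\varphi$ and using (6), we get
$$E|\nabla F-\nabla\hat F|^2\le Cd^Ct^{-2}\iota .$$

Estimate $E\nabla\hat F\nabla\hat F^T$ by Monte Carlo, and let $\Pi$ project on its $q$ leading eigenvectors. The gradient $\nabla F$ takes its values in a fixed subspace of dimension at most $q$. By the optimality of principal components, $\iota':=E|(I-\Pi)\nabla F|^2$ can thus be made smaller than any prescribed inverse polynomial.

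Every log-concave law satisfies $\operatorname{Var}F\le C\,E|x|^2\,E|\nabla F|^2$ (Bobkov, 1999). Apply this to the conditional laws of $p$ given $\Pi x$. Since $|F|\le T$, each conditional variance is at most $T$ times its square root. The Cauchy–Schwarz inequality and regularity then give
$$E\operatorname{Var}(F(W)|\Pi W)\le CT\sqrt{d\iota'}\le\varepsilon/100$$
for $\iota$ small enough. Hence $m$ is within $\sqrt\varepsilon$ in $L^2$ of a function of $\Pi W$. The $q$ eigenvectors, expressed in the original coordinates, give $\hat B$. ∎

### A.3 Proposition 1

For a fixed architecture, consider the sets $F\cap f^{-1}(I)$, indexed by the weights, the biases, $F$ and $I$. They form a family definable in the real field with exponentiation. This structure is o-minimal (Wilkie, 1996), and the members of a definable family in an o-minimal structure have a uniformly bounded number of connected components (van den Dries, 1998, Chapter 3).

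If $f$ is convex or concave, $F\cap f^{-1}(I)$ is a convex set or the complement of one in $F$. Each point of such a complement lies on the boundary of an open halfspace of $F$ contained in that complement. Among any three open halfspaces, two intersect. So there are at most two components. ∎

### A.4 Theorem 3

The pair $(W_d,Y)$ satisfies (A1) and (A2). Write $E(Y|X)=f_0(Z)$, where $Z$ is a standardized version of the indices and $f_0$ is $M$-tame. By the definition of $\beta_d$, some affine function $Z'$ of $W_d$ satisfies $E|Z-Z'|^2\le q\beta_d$.

Let $f_T$ be $f_0$ clipped at level $T$. Since $Ef_0(Z)^4\le1$, Lemma 7 gives
$$\Delta\le E\big(f_0(Z)-f_T(Z')\big)^2\le2/T^2+CT^2\beta_d^{\,c}.$$
Optimizing in $T$ yields $\Delta\le C\beta_d^{\,c/2}$.

Apply Theorem 1 with $\varepsilon=1/d$. Its cost $d^{2C}$ is at most $N$ for $\alpha=1/(2C)$, where $C$ is the constant of that theorem. It remains to note that, under (A4),
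$$R(\hat m)-\sigma^2=E\big(\hat m(W_d)-E(Y|X)\big)^2 .\qquad∎$$
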